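\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\def\d{\partial}
\def\wt{\widetilde}
\def\Id{{\rm Id}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}

\begin{document}
\title[The Navier-Stokes-Fourier equations in the critical energy class]{The compressible Navier-Stokes-Fourier equations in the critical energy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equations of a viscous and heat-conductive ideal gas in $\R^d$, $d=2,3$, at critical regularity. We prove that a solution exists whenever the initial density lies between two positive constants and the initial total energy $E_0$ is small in the scaling invariant Morrey norm $\sup_{x,r}r^{2-d}\int_{B(x,r)}E_0$. The initial temperature may be a measure. The velocity and temperature become bounded and continuous at once, and our condition is also necessary for the estimates that we obtain. In the plane, where no critical theory was available, the condition involves the energy alone. All data with small energy relative to a constant state then generate global solutions, and the flow map of smooth solutions extends continuously to a residual set of such data. Finally, we show that no critical norm yields two-sided pointwise bounds for the density when $d=2$. Uniqueness for every rough datum is left open.
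\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$, velocity $u$ and temperature $\theta$ of a viscous and heat-conductive ideal gas filling $\R^d$ obey the conservation laws
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\d_t\rho+\div(\rho u)=0,\\
&\d_t(\rho u)+\div(\rho u\otimes u)+\nabla P=\div S,\\
&\d_tE+\div\bigl((E+P)u-Su\bigr)=\kappa\Delta\theta.
\end{aligned}\right.
\end{equation}
The pressure, the total energy per unit volume and the viscous stress are
$$P=\rho\theta,\qquad E=\tfrac12\rho|u|^2+c_v\rho\theta,\qquad S=S(\nabla u)=\mu(\nabla u+{}^T\nabla u)+\lambda\div u\,\Id.$$
We take $d\in\{2,3\}$ and constant coefficients such that
$$\mu>0,\qquad 2\mu+d\lambda\geq0,\qquad\kappa>0,\qquad c_v>0.$$
For all $\ell>0$, System \eqref{NSF} is invariant under
\begin{equation}\label{scaling}
(\rho,u,\theta)(t,x)\leadsto(\rho,\ell u,\ell^2\theta)(\ell^2t,\ell x),
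\end{equation}
and a norm on the data is called \emph{critical} if it is unchanged by \eqref{scaling}. The system is also invariant under $(\rho,u,\theta)\leadsto(\ell\rho,u,\theta)(\ell t,\ell x)$, so any constant state with positive density and temperature can be normalized to $(1,0,1)$.

Global smooth solutions near a constant state were found by Matsumura and Nishida \cite{MN}. The theory in critical spaces is due to Danchin \cite{D1,D2}. For $d\geq3$ and $1<p<d$, the system is locally well-posed in
\begin{equation}\label{besov}
\dot B^{\frac dp}_{p,1}\times\dot B^{\frac dp-1}_{p,1}\times\dot B^{\frac dp-2}_{p,1},
\end{equation}
see Chikami and Danchin \cite{CD}. Global solutions in the $L^p$ framework were built by Danchin and He \cite{DH}, and their decay rates were obtained by Danchin and Xu \cite{DX}. It is pointed out in \cite{DX} that the critical theory in $\R^2$ is an open question. The Besov scale has since proved unsuitable for it: Iwabuchi and Ogawa \cite{IO} established ill-posedness in critical Besov spaces when $d=2$. For $d=3$, ill-posedness in \eqref{besov} with $p>3$ is due to Chen, Miao and Zhang \cite{CMZ}.

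A second line of work starts with Hoff \cite{H1,H2}, who used the effective viscous flux to handle discontinuous densities. Global solutions with small energy and vacuum were obtained by Huang and Li \cite{HL} in $\R^3$ and by Fan, Song and Wang \cite{FSW} in $\R^2$. In both papers the energy threshold depends on higher norms such as $\|\nabla u_0\|_{L^2}$. The scaling invariant conditions of J. Li \cite{Li} also involve $\|\nabla u_0\|_{L^2}$; see \cite{XZ} for a recent contribution in that direction. Local well-posedness for discontinuous densities with striated regularity was proved by Fanelli and Mart\'inez-Martini \cite{FM}. All these results require velocities and temperatures with more than critical regularity. At the other end, the large data weak solutions of Feireisl \cite{F} rely on constitutive laws that exclude the ideal gas with constant coefficients.

Two questions therefore remain. Is there a critical theory in the plane? And what is the largest critical class of data for \eqref{NSF}, in the way that $BMO^{-1}$ is for incompressible flows \cite{KT}? We answer both as far as existence and a priori estimates are concerned. The relevant quantity is the concentration of the total energy. To reach it, one has to give up pointwise bounds on the density, on which all the strong solution theories above are based.

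\section{Reformulation of the system and main results}

Write $U=(\rho,u,\theta)$, $\dot f=D_tf=\d_tf+u\cdot\nabla f$, and
$$\sigma=S-P\,\Id,\qquad Q(\nabla u)=S(\nabla u):\nabla u\geq0,\qquad\nu=\lambda+2\mu>0.$$
For smooth solutions, \eqref{NSF} is equivalent to
\begin{equation}\label{NC}
\dot\rho=-\rho\div u,\qquad\rho\dot u=\div\sigma,\qquad c_v\rho\dot\theta=\kappa\Delta\theta+\sigma:\nabla u.
\end{equation}
The effective flux $F=\nu\div u-P$ and the vorticity $\omega^{jk}=\d_ku^j-\d_ju^k$ satisfy
\begin{equation}\label{ell}
\Delta F=\div(\rho\dot u),\qquad\mu\Delta\omega^{jk}=\d_k(\rho\dot u^j)-\d_j(\rho\dot u^k),\qquad\Delta u^j=\d_j\div u+\d_k\omega^{jk}.
\end{equation}
The mass equation becomes a linear equation for the specific volume $v=1/\rho$:
\begin{equation}\label{vol}
\nu\dot v=Fv+\theta.
\end{equation}

We use the uniformly local norms and the Morrey norm
$$\|f\|_{q,r}=\sup_{x\in\R^d}\Bigl(\fint_{B(x,r)}|f|^q\Bigr)^{1/q},\qquad[f]_T=\sup_{0<r^2\leq T}r^2\|f\|_{1,r}.$$
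The norms $\|\cdot\|_{1,r}$ and $[\,\cdot\,]_T$ also make sense for measures. The quantity $[E_0]_\infty$ is critical, and in the plane it equals $\pi^{-1}\int E_0$. Given $M\geq1$, departures of the density from $[\frac1{2M},2M]$ are measured by the convex function
$$\Phi(\rho)=(\rho-2M)_+^{20}+(\rho^{-1}-2M)_+^{20}.$$

\begin{defn}
A \emph{solution} on $[0,T)$ is a triplet $U$ with $\rho>0$ a.e. and $\theta\geq0$, such that $\rho$, $u$, $\theta$, $E$, $\nabla u$, $E|u|$ and $|u||\nabla u|$ belong to $L^1_{loc}([0,T)\times\R^d)$, and such that \eqref{NSF} holds in the sense of distributions, with initial values $(\rho_0,\rho_0u_0,E_0)$ for $(\rho,\rho u,E)$.

A state $U$ is \emph{regular} if $\inf\rho>0$, $\inf\theta>0$ and $U-(\bar\rho,0,\bar\theta)\in\bigcap_kH^k$ for some constants $\bar\rho,\bar\theta>0$. A solution is \emph{regular} if it takes regular values and $U-(\bar\rho,0,\bar\theta)$ is $C^1$ in time with values in every $H^k$.
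\end{defn}

Here is our main result.

\begin{thm}\label{thm1}
Let $M\geq1$. There exist positive constants $\ep_0$, $\alpha$ and $C$, depending only on $M$, $d$ and the coefficients, with the following property. Let $T\in(0,\infty]$, let $\rho_0$ be measurable with $M^{-1}\leq\rho_0\leq M$, let $u_0\in L^2_{loc}$, and let $P_0=\rho_0\theta_0$ be a nonnegative Radon measure. Assume that $E_0=\frac12\rho_0|u_0|^2+c_vP_0$ satisfies
\begin{equation}\label{small}
[E_0]_T\leq\ep\quad\hbox{for some }\ \ep\in(0,\ep_0].
\end{equation}
Then \eqref{NSF} has a solution on $[0,T)$ such that, for $0<t<T$,
\begin{gather}
\sqrt t\,\|u(t)\|_{L^\infty}+t\|\theta(t)\|_{L^\infty}+t\|\nabla u(t)\|_{5,\sqrt t}\leq C\ep^\alpha,\label{est1}\\
\|\Phi(\rho(t))\|_{1,\sqrt t}\leq C\ep.\label{est2}
\end{gather}
For $t>0$, the functions $u$ and $\theta$ are continuous and \eqref{NC} is satisfied.

If the data are regular, then the regular solution exists beyond time $T$ and fulfills \eqref{est1} and \eqref{est2}.
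\end{thm}

Next we consider global solutions near $(1,0,1)$. Let $g(\theta)=\operatorname{sgn}(\theta-1)\sqrt{\theta-1-\log\theta}$, which is a diffeomorphism from $(0,\infty)$ onto $\R$. The relative energy is $\cE(U)=\int h(U)\,dx$, with
$$h(U)=\tfrac12\rho|u|^2+(\rho\log\rho-\rho+1)+c_v\rho\,g(\theta)^2.$$
We measure energy distances by taking the $L^2$ norm of differences of
$$\Xi(U)=\bigl(\sqrt\rho-1,\ \sqrt\rho\,u,\ \sqrt\rho\,g(\theta)\bigr).$$

\begin{thm}\label{thm2}
For all $M\geq1$ there exists $\ep_1>0$ such that the following holds. Let $\cX$ be the set of measurable data $U_0$ with $\theta_0>0$ and
\begin{equation}\label{small2}
M^{-1}\leq\rho_0\leq M,\qquad\cE(U_0)\leq\ep_1,\qquad[h(U_0)]_1\leq\ep_1.
\end{equation}
(If $d=2$, the last condition follows from the second one.) Endow $\cX$ with the complete metric $\|\Xi(U_0)-\Xi(U_0')\|_{L^2}$.
\begin{enumerate}
\item[(i)] Every $U_0\in\cX$ generates a global solution. For $t>0$, the functions $u$ and $\theta$ are continuous, \eqref{NC} holds and $\cE(U(t))\leq\cE(U_0)$. Moreover, $\|u(t)\|_{L^\infty}+\|\theta(t)-1\|_{L^\infty}\to0$ as $t\to\infty$.
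\item[(ii)] If $U_0\in\cX$ is regular, then the regular solution is global.
\item[(iii)] The map $U_0\mapsto\Xi(U)$ given by (ii) extends to a continuous map from a dense $G_\delta$ subset $\cG$ of $\cX$, containing the regular data, to $C(\R_+;L^2)$ endowed with locally uniform convergence. Its values correspond to solutions as in (i).
\end{enumerate}
\end{thm}

Our last statement shows that Condition \eqref{small} cannot be weakened, and that \eqref{est2} cannot be replaced by two-sided pointwise bounds.

\begin{thm}\label{thm3}
(i) Let $U$ be a regular solution on $[0,T]$ and let $\delta\in(0,1]$. If
$$t\bigl(\|u(t)\|_{L^\infty}^2+\|\theta(t)\|_{L^\infty}\bigr)\leq\delta\quad\hbox{and}\quad\|\Phi(\rho(t))\|_{1,\sqrt t}\leq\delta\quad\hbox{for }\ 0<t\leq T,$$
then $[E_0]_T\leq C\delta$.

(ii) Let $d=2$, let $w\in C_c^\infty(\R^2;\R^2)$ be a nonzero radial vector field, and let $A,T>0$. If $\delta>0$ is small enough, and then $\ell>0$ is small enough, the global regular solution with data $\bigl(1,\delta\ell^{-1}w(\cdot/\ell),1\bigr)$ satisfies
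$$\sup_{0\leq t\leq T}\|\log\rho(t)\|_{L^\infty}>A.$$
\end{thm}

A few remarks are in order.
\begin{itemize}
\item The density needs no continuity and need not be close to a constant. For $\theta_0\geq0$, the norm $[\theta_0]_T$ is equivalent to $\sup_{t\leq T}t\|e^{t\Delta}\theta_0\|_{L^\infty}$. The temperature may thus be taken in $B^{-2}_{\infty,\infty}$. For $p\leq d$ we have $\dot B^{d/p-1}_{p,1}\hookrightarrow L^d$. Hence, locally in time, Theorem \ref{thm1} covers all data in \eqref{besov} with $p\leq d$, $\inf\rho_0>0$ and $\theta_0\geq0$.
\item The velocity is taken in the Morrey space used by Kato \cite{Kato} for incompressible flows. By Theorem \ref{thm3}(i), there is no extension of \eqref{est1}--\eqref{est2} to $BMO^{-1}$. The reason is that viscosity turns kinetic energy into heat.
\item One may take $T=\infty$ in Theorem \ref{thm1}. For $d=3$ this allows small data $u_0$ and $\theta_0$ that are homogeneous of degrees $-1$ and $-2$ and bounded on the unit sphere. For $d=2$ it allows any small $u_0\in L^2$ and any small finite measure $P_0$, for instance a point release of heat.
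\item The data in Theorem \ref{thm3}(ii) have norm $\delta\|w\|$ in \emph{every} critical space containing $w$. So the question of \cite{DX} has a negative answer in any framework where small critical data keep $\rho$ and $1/\rho$ bounded. Theorems \ref{thm1} and \ref{thm2} are the positive counterpart.
\item We do not prove uniqueness for every rough datum. What Theorem \ref{thm2}(iii) gives is that, for generic data in the energy class, all regular approximations in $\cX$ converge to the same solution.
\item We treat only the ideal gas, and exclude vacuum in the data. For $d=3$, the low frequency assumption in \eqref{small2} is stronger than the one in \cite{DH}.
\end{itemize}

If $u_0\in L^d+L^\infty$ and $\theta_0\in L^{d/2}+L^\infty$, then H\"older's inequality gives $[E_0]_T\to0$ as $T\to0$. This yields a result for large data.

\begin{cor}
If $\rho_0$ lies between two positive constants, $u_0\in L^d+L^\infty$ and $0\leq\theta_0\in L^{d/2}+L^\infty$, then \eqref{NSF} has a local solution as in Theorem \ref{thm1}. In particular, this is so for all finite energy data in the plane with such a density.
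\end{cor}

Let us explain the proof. The bounds $F,\theta=O(1/t)$ just fail to be integrable in time, so \eqref{vol} gives no pointwise control of the density. We first show that Hoff's estimates for material derivatives \cite{H1,H2} only require $\rho$ and $1/\rho$ to be locally in $L^{20}$. By interpolation, small energy at scale $\sqrt t$ then forces $t(|F|+\theta)$ to be small, as in the $\ep$-regularity theory of geometric flows \cite{St}. Next, the energy bound implies that few particles meet large values of $|F|+\theta$ at early times. As in the John--Nirenberg inequality \cite{JN}, this gives exponential tails for $\log\rho$. Finally, the set where the density leaves $[\frac1{2M},2M]$ is exponentially small. This is what allows us to propagate the Morrey norm of the energy with a linear estimate, and to close the argument.

Section \ref{s:tools} collects the tools. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s:exist}, \ref{s:global} and \ref{s:opt}, respectively.

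\section{Notation and basic tools}\label{s:tools}

Unless otherwise stated, $C$ and $c$ are positive constants depending only on $M$, $d$ and the coefficients. We write $f\approx g$ if $cg\leq f\leq Cg$. If $B$ is a ball, then $2B$ is the concentric ball with twice the radius. By covering,
\begin{equation}\label{cover}
(r/r')^{d/q}\|f\|_{q,r}\leq\|f\|_{q,r'}\leq C\|f\|_{q,r}\quad\hbox{for }\ r\leq r'.
\end{equation}
The flow of $u$ is denoted by $X(t,y)$. It maps the measure $\rho_0\,dy$ to $\rho(t)\,dx$. We set
$$\cY(t)=\|u(t)\|_{L^\infty}+\|\theta(t)\|_{L^\infty}+\|\nabla u(t)\|_{5,1}+\|\rho(t)\|_{20,1}+\|\rho^{-1}(t)\|_{20,1}.$$

We localize with the weights $\phi(x)=\exp(-\sqrt{1+|x-x_0|^2})$, and all constants are independent of $x_0$. We have $|\nabla\phi|+|\nabla^2\phi|\leq C\phi$, and the values of $\phi$ on a ball of radius $2$ are comparable. Estimates on unit balls can therefore be summed against $\phi$. We shall use freely that
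$$\frac d{dt}\int\rho f\phi=\int\rho(\dot f\phi+fu\cdot\nabla\phi),\qquad\frac d{dt}\int f\phi=\int(\dot f+f\div u)\phi+fu\cdot\nabla\phi,$$
that $D_t\d_jf=\d_j\dot f-\d_ju\cdot\nabla f$, and that for any vector field $J$,
\begin{equation}\label{comm}
(D_t+\div u)(\rho f)=\rho\dot f,\qquad(D_t+\div u)\div J=\div(\dot J+J\div u-J\cdot\nabla u).
\end{equation}
Since $\div S(\nabla z)=\mu\Delta z+(\lambda+\mu)\nabla\div z$ and $\lambda+\mu\geq0$, integration by parts gives
\begin{equation}\label{korn}
\int S(\nabla z):\nabla(z\phi)\geq\frac\mu2\int|\nabla z|^2\phi-C\int|z|^2\phi.
\end{equation}

\begin{lem}\label{l:poinc}
Let $B$ be a ball of radius $r$ with $\fint_B\rho^{-1}\leq K$. Then, for all $\delta>0$,
$$\Bigl(\fint_B|f|^{10/3}\Bigr)^{3/5}\leq\delta r^2\fint_B|\nabla f|^2+C_{\delta,K}\fint_B\rho f^2.$$
\end{lem}
\begin{proof}
Take $r=1$. The embedding $H^1(B)\hookrightarrow L^{10/3}(B)$ is compact, so $\|f\|_{L^{10/3}}\leq\delta\|\nabla f\|_{L^2}+C_\delta\|f\|_{L^1}$ by Ehrling's lemma. Moreover, $\|f\|_{L^1}^2\leq\int_B\rho^{-1}\int_B\rho f^2$.
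\end{proof}

We use the interior $W^{1,s}$ and $W^{2,s}$ estimates for the Laplacian, $1<s<\infty$. We also need the local form of the logarithmic inequality of \cite{BKM}. If $B$ is a unit ball and $\Delta f=\div(f_1+f_2)$ in $2B$, then
\begin{equation}\label{log}
\|\nabla f\|_{L^\infty(B)}\leq C\bigl(1+\|f\|_{L^1}+\|f_1\|_{W^{1,4}}+\|f_2\|_{L^\infty}\log(2+\|f_2\|_{W^{1,4}})\bigr),
\end{equation}
where the norms on the right are taken on $2B$.

Finally, we recall the classical local theory, see \cite{Ka,MN}.

\begin{prop}\label{p:local}
Regular data generate a unique maximal regular solution, defined on some interval $[0,T^*)$. If $T^*<\infty$, then
$$\|U-(\bar\rho,0,\bar\theta)\|_{H^3}+\|\rho^{-1}\|_{L^\infty}+\|\theta^{-1}\|_{L^\infty}$$
is unbounded on $[0,T^*)$. If $\bar\rho=\bar\theta=1$, then
\begin{equation}\label{entropy}
\frac d{dt}\cE(U)+\int\Bigl(\frac{Q(\nabla u)}\theta+\kappa|\nabla\log\theta|^2\Bigr)=0.
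\end{equation}
\end{prop}

\section{The proof of the existence theorem}\label{s:exist}

We prove Theorem \ref{thm1} in five steps. The first four concern regular solutions.

\subsubsection*{Step 1: Smoothing without pointwise bounds on the density}

Set $q=40/21$. Then $\frac1q=\frac12+\frac1{40}$, and $W^{1,q}$ embeds compactly in $L^5$ on balls, because $\frac1q-\frac1d<\frac15$.

\begin{lem}\label{l:reg}
Let $U$ be a regular solution on $[1,4]$ with $\cY\leq K$ on that interval. Let $B$ be a unit ball and $I=[2,4]$. Then
\begin{multline}\label{reg}
\|(F,\omega)\|_{L^\infty(I;W^{1,q}(B))}+\|(F,\omega)\|_{L^2(I;W^{1,4}(B))}\\
+\|(u,\theta)\|_{L^\infty(I;W^{1,5}(B))}+\|\d_t(u,\theta)\|_{L^2(I\times B)}\leq C_K.
\end{multline}
Let $\bar\theta\in[0,K]$ and
$$\zeta(t)=\Bigl(\int_{2B}\bigl(|u|+|\theta-\bar\theta|+|P-\bar\theta|\bigr)(t)\,dx\Bigr)^2.$$
There is an absolute constant $\alpha\in(0,1)$ such that
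\begin{gather}
\|(u,\theta-\bar\theta)(t)\|_{L^\infty(B)}+\|(\nabla u,F+\bar\theta)(t)\|_{L^5(B)}\leq C_K\zeta(t)^\alpha\quad\hbox{for }\ t\in I,\label{int1}\\
\int_I\|F+\bar\theta\|_{L^\infty(B)}\,dt\leq C_K\sup_I\zeta^\alpha.\label{int2}
\end{gather}
\end{lem}

\begin{proof}
In this proof, the constants may depend on $K$. Set $H=1+|\nabla u|+\rho+\rho^{-1}$. Then $\|H\|_{5,1}\leq C$ and $|\sigma|+P\leq CH$. H\"older's inequality and Lemma \ref{l:poinc} give, for all $f$ and $\delta>0$,
\begin{equation}\label{mult}
\int H^2f^2\phi\leq\delta\int|\nabla f|^2\phi+C_\delta\int\rho f^2\phi.
\end{equation}
Since $\|\rho f\|_{L^q}\leq\|\sqrt\rho\|_{L^{40}}\|\sqrt\rho f\|_{L^2}$, the temperature equation implies that
\begin{equation}\label{W2q}
\|\theta\|_{W^{2,q}(B)}\leq C\bigl(1+\|\sqrt\rho\,\dot\theta\|_{L^2(2B)}\bigr).
\end{equation}
By Ehrling's lemma, $\|\nabla\theta\|_{L^{10/3}(B)}\leq\delta\|\theta\|_{W^{2,q}(B)}+C_\delta$. Therefore
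\begin{equation}\label{multT}
\int H^2|\nabla\theta|^2\phi\leq\delta\int\rho\dot\theta^2\phi+C_\delta.
\end{equation}

\emph{First derivatives.} Testing the temperature equation with $\theta\phi$ gives $\int_1^4\!\int|\nabla\theta|^2\phi\leq C$. Testing it with $\dot\theta\phi$ gives
$$\begin{aligned}
\frac\kappa2\frac d{dt}\int|\nabla\theta|^2\phi+c_v\int\rho\dot\theta^2\phi
&\leq C\int\bigl(H|\nabla\theta|^2+(|\nabla\theta|+H^2)|\dot\theta|\bigr)\phi\\
&\leq\frac{c_v}4\int\rho\dot\theta^2\phi+C\int\bigl(H|\nabla\theta|^2+H^5\bigr)\phi.
\end{aligned}$$
We use \eqref{multT} and integrate from a time in $[1,\frac32]$ at which $\int|\nabla\theta|^2\phi\leq C$. This yields $\int_{3/2}^4\int\rho\dot\theta^2\phi\leq C$.

Because $\dot P=\rho\dot\theta-P\div u$, we have
$$\sigma:\nabla\dot u=D_t\bigl(\tfrac12Q(\nabla u)-P\div u\bigr)+\rho\dot\theta\div u+O(H^3).$$
Testing the momentum equation with $\dot u\phi$ thus gives
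$$\frac12\int\rho|\dot u|^2\phi+\frac d{dt}\int\bigl(\tfrac12Q(\nabla u)-P\div u\bigr)\phi\leq C\int(H^3+\rho\dot\theta^2)\phi.$$
The integral under the time derivative is bounded by assumption. Hence
\begin{equation}\label{first}
\int_{3/2}^4\int\rho(|\dot u|^2+\dot\theta^2)\phi\leq C.
\end{equation}

\emph{Second derivatives.} Apply $D_t+\div u$ to the last two equations of \eqref{NC}. By \eqref{comm},
$$\rho D_t\dot u=\div\bigl(S(\nabla\dot u)+R_1\bigr),\qquad c_v\rho D_t\dot\theta=\div(\kappa\nabla\dot\theta+R_2)+R_3,$$
where
$$|R_1|\leq C(H|\dot\theta|+H^2),\qquad|R_2|\leq CH|\nabla\theta|,\qquad|R_3|\leq C(H|\nabla\dot u|+H^2|\dot\theta|+H^3).$$
Test these equations with $\dot u\phi$ and $\dot\theta\phi$, and set $y=\int\rho(|\dot u|^2+c_v\dot\theta^2)\phi$. Then \eqref{korn} and Young's inequality give
$$y'+c\int\bigl(|\nabla\dot u|^2+|\nabla\dot\theta|^2\bigr)\phi\leq C\int H^2\bigl(|\dot u|^2+\dot\theta^2+|\nabla\theta|^2+H^2\bigr)\phi.$$
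By \eqref{mult} and \eqref{multT}, the right side is at most half the dissipation plus $C(1+y)$. By \eqref{first}, we have $y\leq C$ at some time in $[\frac32,2]$. Gronwall's lemma and \eqref{mult} now give
$$\sup_Iy+\int_I\int\bigl(|(\dot u,\dot\theta)|^2+|\nabla(\dot u,\dot\theta)|^2\bigr)\phi\leq C.$$
Thus $\rho\dot u$ is bounded in $L^\infty(I;L^q(2B))$. It is also bounded in $L^2(I;L^4(2B))$, because $\|\rho\dot u\|_{L^4}\leq\|\rho\|_{L^{12}}\|\dot u\|_{L^6}$. Inequality \eqref{reg} follows from \eqref{ell} and \eqref{W2q}.

\emph{Interpolation.} Since $\zeta\leq C$, we may decrease $\alpha$ at each stage. Interpolation between $L^1$ and $W^{1,5}$ bounds $(u,\theta-\bar\theta)$ in $L^\infty(B)$ by $C\zeta^\alpha$. Interpolation between $L^1$ and $L^{20}$ does the same for $P-\bar\theta$ in $L^5(2B)$.

Let $f$ be either $F+\bar\theta=\nu\div u-(P-\bar\theta)$ or $\omega$. Mollify $f$ at a scale $r\in(0,\frac12)$. By the definition of $\zeta$, the mollified function is $O(r^{-1-d}\zeta^{1/2})$ on $\frac32B$. By the $W^{1,q}$ bound, the remainder is $O(r^\gamma)$ in $L^5(\frac32B)$, where $\gamma=1-d(\frac1q-\frac15)>0$. Optimizing in $r$ gives $\|f\|_{L^5(\frac32B)}\leq C\zeta^\alpha$. The last identity of \eqref{ell} then bounds $\nabla u$ in $L^5(B)$, which proves \eqref{int1}.

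Finally, as $d<4$, there is $a\in(0,1)$ such that $\|f\|_{L^\infty(B)}\leq C\|f\|_{L^5(B)}^a\|f\|_{W^{1,4}(B)}^{1-a}$. Together with \eqref{reg}, this gives \eqref{int2}.
\end{proof}

\subsubsection*{Step 2: Propagation of the energy concentration}

\begin{lem}\label{l:energy}
Let $U$ be a regular solution on $[0,t]$ and let $\beta\in(0,1]$. Assume that
$$s\bigl(\|u(s)\|_{L^\infty}^2+\|\theta(s)\|_{L^\infty}\bigr)\leq1\quad\hbox{and}\quad\|\Phi(\rho(s))\|_{1,\sqrt s}\leq\beta\quad\hbox{for }\ 0<s\leq t.$$
Then
\begin{equation}\label{equiv}
r^2\|E(t)\|_{1,r}+\beta\approx r^2\|E_0\|_{1,r}+\beta\quad\hbox{for all }\ r\geq\sqrt t.
\end{equation}
If $t\leq1$, then for every unit ball $B$,
\begin{equation}\label{flux}
\int_0^t\!\int_B\Bigl(s^{1/2}|\nabla u|^2+s^{-1/2}(|u|^2+\theta+E)\Bigr)dx\,ds\leq Ct^{2/5}\bigl(\|E_0\|_{1,1}+\beta\bigr).
\end{equation}
\end{lem}

\begin{proof}
Assume first that $t\leq1$. Set $\mathcal I(s)=\int E(s)\phi$ and $\mathcal I^*=\sup_{[0,t]}\mathcal I$. On the set $\Omega$ where $\rho(s)\notin[\frac1{4M},4M]$, we have
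$$(\rho+\rho^{-1})^{10}E\leq Cs^{-1}\Phi(\rho),$$
because $E\leq C\rho/s$. Also, $\int\Phi(\rho)\phi\leq C\beta$ by \eqref{cover}. H\"older's inequality on $\Omega$ gives
$$\int(\rho+\rho^{-1})E\phi\leq C\mathcal I+C\mathcal I^{9/10}(\beta/s)^{1/10}\leq Cs^{-1/10}(\mathcal I^*+\beta).$$
Since $|u|^2+\theta\leq CE/\rho$ and $sP^2\leq C\rho E$, it follows that
\begin{equation}\label{unw}
\int\bigl(|u|^2+\theta+sP^2\bigr)\phi\leq Cs^{-1/10}(\mathcal I^*+\beta).
\end{equation}
Test the momentum equation with $u\phi$. By \eqref{korn} and \eqref{unw},
$$\frac12\frac d{ds}\int\rho|u|^2\phi+\frac\mu4\int|\nabla u|^2\phi\leq C\int\bigl(P^2+|u|^2+s^{-1/2}E\bigr)\phi\leq Cs^{-11/10}(\mathcal I^*+\beta).$$
Multiply by $s^{1/2}$, integrate, and use \eqref{unw} again. We obtain
\begin{equation}\label{flux2}
\int_0^t\!\int\Bigl(s^{1/2}|\nabla u|^2+s^{-1/2}(|u|^2+\theta+E)\Bigr)\phi\leq Ct^{2/5}(\mathcal I^*+\beta).
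\end{equation}
The third equation of \eqref{NSF} gives $|\mathcal I'|\leq C\int(E|u|+|u||\nabla u|+\theta)\phi$. So \eqref{flux2} implies
$$\int_0^t|\mathcal I'|\,ds\leq Ct^{2/5}(\mathcal I^*+\beta).$$
Hence there is $\tau_0\in(0,1)$ such that, if $t\leq\tau_0$, then $\mathcal I^*\leq2\mathcal I(s)+\beta$ for \emph{every} $s\in[0,t]$.

Taking the supremum over $x_0$ gives \eqref{equiv} for $r=1$ and $t\leq\tau_0$. By scaling, \eqref{equiv} holds whenever $t\leq\tau_0r^2$. The general case follows by applying this with the radius $r/\sqrt{\tau_0}$ and using \eqref{cover}. Finally, \eqref{equiv} at the times $s\leq t$ bounds $\mathcal I^*$, and \eqref{flux} follows from \eqref{flux2}.
\end{proof}

\subsubsection*{Step 3: Exponential tails for the density, and a priori estimates}

Let $U$ be the maximal regular solution with regular data as in Theorem \ref{thm1}, where $T<\infty$. For $0<t\leq T$ with $t<T^*$, let $\cN(t)$ and $\cR(t)$ be the left sides of \eqref{est1} and \eqref{est2}, and let
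$$\cM(t)=\sup_{t\leq r^2\leq T}r^2\|E(t)\|_{1,r}.$$
These functions are continuous. As $t\to0$, we have $\cN\to0$, $\cR\to0$ and $\limsup\cM\leq\ep$. Let $\Lambda\geq2$ be a constant to be fixed below, with $\Lambda\ep\leq1$. Assume that
\begin{equation}\label{boot}
\cN\leq1,\qquad\cR\leq1,\qquad\cM\leq\Lambda\ep\qquad\hbox{on }\ (0,T'].
\end{equation}
We shall improve these three bounds. The constants below do not depend on $\Lambda$ or $\ep$. Note that $|X(t,y)-y|\leq2\sqrt t$.

Fix $t\leq T'$ and apply \eqref{scaling} with $\ell=\sqrt t/2$, so that $[t/4,t]$ becomes $[1,4]$. By \eqref{boot}, the rescaled solution satisfies $\cY\leq C$. We use Lemma \ref{l:reg} with $\bar\theta=0$. The Cauchy--Schwarz inequality gives
$$\zeta\leq\ C\int_{2B}\rho|u|^2\int_{2B}\rho^{-1}+C\int_{2B}\rho\theta\int_{2B}\bigl(\rho^{-1}\theta+\rho\theta\bigr)\leq C\int_{2B}E.$$
Set $G=(|F|+\theta)/\nu$. Going back to the original variables, \eqref{int1} and \eqref{int2} yield
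\begin{equation}\label{G1}
\cN(t)+\sup_y\int_{t/2}^tG(s,X(s,y))\,ds\leq\eta,\qquad\hbox{with }\ \eta=C_1(\Lambda\ep)^\alpha.
\end{equation}
By \eqref{int1} and H\"older's inequality, we also have for all $x$,
$$t\fint_{B(x,\ell)}\rho G(t)\leq C\Bigl(t\fint_{B(x,2\ell)}E(t)\Bigr)^\alpha.$$
Average this over the points $x$ of a ball of radius $2r$ and use Jensen's inequality. We get
\begin{equation}\label{G2}
t\|\rho G(t)\|_{1,r}\leq C\bigl(t\|E(t)\|_{1,r}\bigr)^\alpha\leq C(t/r^2)^\alpha\quad\hbox{for }\ t\leq r^2\leq T.
\end{equation}

Now let $A(t,y)=\int_0^tG(s,X(s,y))\,ds$. By \eqref{vol}, we have $-Gv\leq\dot v\leq G\max(v,1)$. Hence
\begin{equation}\label{logrho}
|\log\rho(t,X(t,y))|\leq\log M+A(t,y).
\end{equation}
Let $B$ be a ball of radius $\sqrt t$. The particles that are in $B$ at time $t$ start from $3B$, and those starting from $3B$ stay in $5B$ up to time $t$. Conservation of mass and \eqref{G2} with $r=\sqrt t$ give, for $\tau\leq t$,
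\begin{equation}\label{early}
\int_{3B}A(\tau,y)\rho_0(y)\,dy\leq\int_0^\tau\!\int_{5B}\rho G\,dx\,ds\leq C|B|(\tau/t)^\alpha.
\end{equation}
On the other hand, \eqref{G1} gives $A(t,y)\leq A(2^{-k}t,y)+k\eta$ for all integers $k\geq0$. Given $j\geq1$, let $k$ be the integer part of $j\log2/(2\eta)$. If $A(t,y)>j\log2$, then $A(2^{-k}t,y)>\frac12\log2$. So, by \eqref{early} and Chebyshev's inequality,
$$\int_{3B}\mathbf 1_{\{A(t,y)>j\log2\}}\,\rho_0\,dy\leq C|B|2^{-\alpha k}\leq C|B|2^{-cj/\eta}.$$
By \eqref{logrho}, $\Phi(\rho)$ vanishes where $A\leq\log2$, and $\Phi(\rho)/\rho\leq(2^{j+1}M)^{21}$ where $A\leq(j+1)\log2$. If $\eta$ is small enough, we conclude that
$$\fint_B\Phi(\rho(t))\,dx\leq C\sum_{j\geq1}2^{21j}\,2^{-cj/\eta}\leq Ce^{-c/\eta}.$$
Thus $\cR\leq\beta$ on $(0,T']$, with $\beta=Ce^{-c/\eta}$. If $\beta\leq1$, Lemma \ref{l:energy} gives
$$\cM\leq C_2(\ep+\beta)\quad\hbox{on }\ (0,T'].$$

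We now fix $\Lambda=4\max(C_2,1)$. Since $\eta$ is a constant times $\ep^\alpha$, we have $\beta=o(\ep)$ as $\ep\to0$. So we can choose $\ep_0$ such that $\eta\leq\frac12$ and $\beta\leq\ep\leq\frac12$ whenever $\ep\leq\ep_0$. All the bounds in \eqref{boot} are then improved by a factor $2$. By continuity, \eqref{est1} and \eqref{est2} hold for all $t\leq T$ with $t<T^*$.

\subsubsection*{Step 4: Continuation of regular solutions}

Step 3 and the next lemma show that $T^*>T$. This proves the last assertion of Theorem \ref{thm1}.

\begin{lem}\label{l:cont}
If a maximal regular solution has $T^*<\infty$, then $\cY(t)$ is unbounded as $t\to T^*$.
\end{lem}

\begin{proof}
We may assume that $\bar\rho=\bar\theta=1$. Suppose that $\cY$ is bounded near $T^*$. The constants may now depend on the solution.

Apply Lemma \ref{l:reg}, after scaling, on intervals of a fixed small length. We obtain an interval $I=[t_1,T^*)$ such that $\theta$ is bounded in $L^\infty(I;W^{1,5}(B))$ and $(F,\omega)$ is bounded in $L^2(I;W^{1,4}(B))$, uniformly in the unit ball $B$. Particles move by a bounded distance during $I$. So $G$ is uniformly integrable along trajectories, and $z=\log\rho$ is bounded by \eqref{vol}. In particular, the Jacobian of the flow is bounded above and below.

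Let $Z(t)=2+\sup_{[t_1,t]}\|\nabla z\|_{4,1}$. From $\nu\dot z=-F-P$ we get
$$|D_t\nabla z|\leq C(1+|\nabla u|)|\nabla z|+C(|\nabla F|+|\nabla\theta|).$$
By \eqref{ell} and \eqref{log},
$$\|\nabla u\|_{L^\infty(B)}\leq C\bigl(\|(F,\omega)\|_{W^{1,4}(2B)}+\log Z\bigr).$$
Integrating along trajectories and taking local $L^4$ norms yields $Z(t)\leq C\exp(C\int_{t_1}^t\log Z)$. By Gronwall's lemma applied to $\log Z$, the function $Z$ is bounded. Consequently,
\begin{equation}\label{lip}
\sup_y\int_I|\nabla u|(s,X(s,y))\,ds\leq C.
\end{equation}

Set $V=(u,\theta-1)$. By \eqref{entropy}, $(z,V)$ is bounded in $L^2$. We have $\d_tV-\rho^{-1}\cA V=f$, where
$$\begin{gathered}
\cA V=\bigl(\div S(\nabla u),\ c_v^{-1}\kappa\Delta\theta\bigr),\\
f=\bigl(-u\cdot\nabla u-\nabla\theta-\theta\nabla z,\ -u\cdot\nabla\theta+c_v^{-1}(\rho^{-1}Q(\nabla u)-\theta\div u)\bigr).
\end{gathered}$$
Apply $\nabla^{k-1}$ and test with $-\cA\nabla^{k-1}V$. For some $y_k\approx\|\nabla^kV\|_{L^2}^2$, we get
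\begin{equation}\label{Hk}
y_k'+c\|\nabla^{k+1}V\|_{L^2}^2\leq C\|\nabla^{k-1}f\|_{L^2}^2+C\|[\nabla^{k-1},\rho^{-1}]\cA V\|_{L^2}^2.
\end{equation}

Take $k=2$. The function $H_1=1+|\nabla V|+|\nabla z|$ is bounded in the norm $\|\cdot\|_{4,1}$, and
$$|\nabla f|+|[\nabla,\rho^{-1}]\cA V|\leq C\bigl(|\nabla^2z|+H_1|\nabla^2V|+H_1^2|\nabla V|\bigr).$$
On unit balls, $H^3$ embeds compactly in $W^{2,4}$ and in $W^{1,\infty}$. Summing over such balls, we find that the right side of \eqref{Hk} is at most $\delta\|\nabla^3V\|_{L^2}^2+C\|\nabla^2z\|_{L^2}^2+C_\delta$. Moreover, $\dot z=-\div u$ gives
$$|D_t\nabla^2z|\leq C\bigl(|\nabla u||\nabla^2z|+H_1|\nabla^2u|+|\nabla^3u|\bigr).$$
By \eqref{lip}, $\|\nabla^2z(t)\|_{L^2}\leq C+C\int_{t_1}^t\|V\|_{H^3}$. Gronwall's lemma now bounds $(z,V)$ in $L^\infty(I;H^2)$ and $V$ in $L^2(I;H^3)$.

Take $k=3$. As $H^2$ is an algebra,
$$\|f\|_{H^2}\leq C(1+\|V\|_{H^3})\bigl(1+\|(z,V)\|_{H^3}\bigr).$$
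The $L^2$ norm of the commutator is at most
$$C\bigl(\|\nabla^2V\|_{L^\infty}+\|\nabla^3V\|_{L^4}\bigr)\leq\delta\|\nabla^4V\|_{L^2}+C_\delta.$$
The standard transport estimate gives $\frac d{dt}\|z\|_{H^3}\leq C\|u\|_{H^3}\|z\|_{H^3}+C\|u\|_{H^4}$. Since $V\in L^2(I;H^3)$, Gronwall's lemma bounds $(z,V)$ in $L^\infty(I;H^3)$.

Finally, $c_v\dot\theta-\kappa\rho^{-1}\Delta\theta\geq-\theta\div u$, so the minimum principle bounds $1/\theta$. This contradicts Proposition \ref{p:local}.
\end{proof}

\subsubsection*{Step 5: Rough data}

By scaling, we may assume that $T\geq1$. Let $(\varrho_n)$ be a sequence of nonnegative mollifiers. Let $\chi_n\in C_c^\infty$ take values in $[0,1]$ and equal $1$ on $B(0,n)$. Define regular data by
$$(\rho_0^n,\rho_0^nu_0^n,P_0^n)=\chi_n\,\varrho_n*(\rho_0,\rho_0u_0,P_0)+(1-\chi_n)(1,0,0)+(0,0,1/n).$$
Then $M^{-1}\leq\rho_0^n\leq M$, and $(\rho_0^n,\rho_0^nu_0^n,E_0^n)$ tends to $(\rho_0,\rho_0u_0,E_0)$ in the sense of distributions. The energy is a convex function of $(\rho,\rho u,P)$, so $E_0^n\leq\varrho_n*E_0+c_v/n$. Hence $[E_0^n]_{T_n}\leq2\ep$ for $T_n=\min(T,\sqrt n)$ and $n$ large. After halving $\ep_0$, the previous steps provide regular solutions $U^n$ on $[0,T_n]$ that satisfy \eqref{est1} and \eqref{est2} uniformly.

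By \eqref{reg}, on compact subsets of $(0,T)\times\R^d$, the pair $(u^n,\theta^n)$ is bounded in $L^\infty_tW^{1,5}_x$ and its time derivative is bounded in $L^2$. Up to extraction, it converges locally uniformly to some $(u,\theta)$, and $\nabla u^n\rightharpoonup\nabla u$. By the mass equation and \eqref{est2}, we may also assume that $\rho^n(t)\rightharpoonup\rho(t)$ in $L^{20}_{loc}$ for all $t\in(0,T)$.

Every term of \eqref{NSF} is linear in $\rho$ or in $\nabla u$, with coefficients that are polynomials in $(u,\theta)$. So we can pass to the limit for $t>0$. By \eqref{flux}, \eqref{est1} and \eqref{est2}, the contribution of $0<t<\tau$ to the weak formulation is $O(\tau^{2/5})$, uniformly in $n$. Hence $U$ is a solution with the prescribed data. Estimates \eqref{est1} and \eqref{est2} pass to the limit by convexity.

For $t>0$, the pair $(u,\theta)$ is bounded and belongs to $H^1_{loc}$ in space and time. The mass equation therefore gives $\d_t(\rho f)+\div(\rho uf)=\rho\dot f$ for $f=u$, $|u|^2$ and $\theta$. It follows that $\rho\dot u=\div\sigma$. Multiplying this by $u$ and subtracting the result from the energy equation gives the last equation of \eqref{NC}. Theorem \ref{thm1} is proved.\qed

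\section{The proof of the global result}\label{s:global}

\subsubsection*{Step 1: Bounds for large times}

Let $U_0\in\cX$ be regular. Since $\theta\leq2g(\theta)^2+2$, we have $E_0\leq C(h(U_0)+1)$. Hence $[E_0]_{T_0}\leq C(\ep_1+T_0)$ for $T_0\leq1$. We fix $T_0$ such that Theorem \ref{thm1} applies on $[0,T_0]$ for all small $\ep_1$. Then $\cY\leq K_0$ on $[T_0/4,T_0]$, for some constant $K_0$.

Let $K_1>K_0$ be a constant to be chosen, and assume that $\cY\leq K_1$ on $[T_0/4,T']$, where $T_0\leq T'<T^*$. By \eqref{entropy}, $\cE(U(t))\leq\ep_1$. By the Cauchy--Schwarz inequality, this implies for all unit balls $B$ that
$$\int_B\bigl(|u|+|\theta-1|+|P-1|\bigr)\leq C_{K_1}\sqrt{\ep_1}\quad\hbox{on }\ [T_0/4,T'].$$
Apply Lemma \ref{l:reg} on the intervals $[t-\frac34T_0,t]$ with $T_0\leq t\leq T'$, after a time translation and the scaling $\ell^2=T_0/4$, and with $\bar\theta=\ell^2$. With $\eta_1=C_{K_1}\ep_1^\alpha$, we get for $T_0\leq s\leq t\leq T'$,
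\begin{equation}\label{late}
\begin{gathered}
\|(u,\theta-1)(t)\|_{L^\infty}+\|\nabla u(t)\|_{5,1}\leq\eta_1,\\
\sup_y\int_s^t|F+1|(\tau,X(\tau,y))\,d\tau\leq\eta_1(1+t-s).
\end{gathered}
\end{equation}
Along a trajectory, set $\Pi(s,t)=\exp(\nu^{-1}\int_s^tF)$. If $\eta_1$ is small, then $\frac12\leq\theta\leq2$ and
$$\tfrac12e^{-2(t-s)/\nu}\leq\Pi(s,t)\leq2e^{-(t-s)/(2\nu)}.$$
By \eqref{vol},
$$v(t)=\Pi(T_0,t)v(T_0)+\nu^{-1}\int_{T_0}^t\Pi(s,t)\theta(s)\,ds.$$
Hence, with $\tau=t-T_0$,
$$\tfrac12e^{-2\tau/\nu}v(T_0)+\tfrac18(1-e^{-2\tau/\nu})\leq v(t)\leq2e^{-\tau/(2\nu)}v(T_0)+8.$$
It follows that $\rho^{\pm1}(t)\leq C_3+C_3e^{-c\tau}\rho^{\pm1}(T_0)$ along each trajectory, with constants independent of $K_1$.

Let $B$ be a unit ball, and let $B_\pm$ be the part of $B$ where $\rho^{\pm1}(t)>2C_3$. There we have $\rho^{\pm1}(t)\leq2C_3e^{-c\tau}\rho^{\pm1}(T_0)$. At time $T_0$, the corresponding particles lie in a ball $B'$ of radius $1+\tau$. Changing variables by the flow, whose Jacobian is $\rho(T_0)/\rho(t)$, we get
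$$\int_{B_\pm}\rho^{\pm20}(t)\,dx\leq Ce^{-c\tau}\int_{B'}\rho^{\pm20}(T_0)\,dy\leq CK_0^{20}.$$
Together with \eqref{late}, this gives $\cY\leq C_4(1+K_0)$ on $[T_0/4,T']$, where $C_4\geq1$ is independent of $K_1$.

We choose $K_1=2C_4(1+K_0)$, and then $\ep_1$ so small that $\eta_1$ is as small as required above. By continuity, $\cY\leq K_1$ on $[T_0/4,T^*)$. Lemma \ref{l:cont} gives $T^*=\infty$, which proves (ii).

\subsubsection*{Step 2: Rough data and convergence to equilibrium}

Given $U_0\in\cX$, set
$$(\rho_0^n,\rho_0^nu_0^n,P_0^n)=\chi_n\,\varrho_n*(\rho_0,\rho_0u_0,P_0)+(1-\chi_n)(1,0,1).$$
The function $h$ is convex in $(\rho,\rho u,P)$, so $h(U_0^n)\leq\varrho_n*h(U_0)$. Thus $U_0^n$ is a regular element of $\cX$. Moreover, $U_0^n\to U_0$ a.e. and $|\Xi(U_0^n)|^2\leq C\varrho_n*h(U_0)$. By dominated convergence, $U_0^n\to U_0$ in $\cX$. Hence the regular data are dense in $\cX$.

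Let $(U_0^n)$ be any sequence of regular data converging to $U_0$ in $\cX$. The bounds of Step 1 are uniform, so the compactness argument of Step 5 in Section \ref{s:exist} applies on $\R_+$. It gives a global solution $U$. We have $\cE(U_0^n)\to\cE(U_0)$, so $\cE(U(t))\leq\cE(U_0)$ by lower semicontinuity. By \eqref{entropy} and \eqref{late}, $\nabla(u,\theta)\in L^2((1,\infty)\times\R^d)$. By \eqref{reg}, $(u,\theta)$ is uniformly continuous on $[1,\infty)\times\R^d$.

Suppose that $|(u,\theta-1)(t_k,x_k)|\geq\delta>0$ for some points with $t_k\to\infty$. Along a subsequence, the translates of $(u,\theta)$ by $(t_k,x_k)$ converge locally uniformly to a function independent of $x$. So, for any $R$, we have $|(u,\theta-1)(t_k)|\geq\delta/2$ on $B(x_k,R)$ for large $k$. But $h$ is bounded below by a positive constant on such states. For large $R$, this contradicts $\cE(U(t_k))\leq\ep_1$. This proves (i).

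\subsubsection*{Step 3: Continuity of the flow map}

Fix $T>0$ and a regular solution $\wt U$ with data in $\cX$. Let $U$ be any other such solution. We claim that
\begin{equation}\label{stab}
\sup_{0\leq t\leq T}\|\Xi(U(t))-\Xi(\wt U(t))\|_{L^2}\leq C\|\Xi(U_0)-\Xi(\wt U_0)\|_{L^2},
\end{equation}
where, throughout this step, constants depend on $\wt U$ and $T$ but not on $U$. We use the relative energy method of \cite{FN}. Set $w=u-\wt u$, $a=\rho/\wt\rho$, $b=\theta/\wt\theta$ and
$$\wt h=\tfrac12\rho|w|^2+\rho\wt\theta\bigl(c_vg(b)^2+\log a-1+a^{-1}\bigr),\qquad\cH=\int\wt h.$$
We have $|g(b)|\approx|g(\theta)-g(\wt\theta)|$. Hence $|\Xi(U)-\Xi(\wt U)|^2\leq C\wt h$, and the reverse inequality holds when $M^{-1}\leq\rho\leq M$. It therefore suffices to prove that $\cH(t)\leq C\cH(0)$.

Let $D_t$ be the material derivative of $U$, and write $Q=Q(\nabla u)$ and $\wt Q=Q(\nabla\wt u)$. Then
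$$\begin{aligned}
\rho D_tw&=\div(\sigma-\wt\sigma)-(a-1)\div\wt\sigma-\rho w\cdot\nabla\wt u,\\
D_t\log a&=-\div w-w\cdot\nabla\log\wt\rho,\\
c_vD_t\log b&=\frac{\kappa\Delta\theta+Q}P-\frac{\kappa\Delta\wt\theta+\wt Q}{\wt P}-\div w-c_vw\cdot\nabla\log\wt\theta.
\end{aligned}$$
Multiply these equations by $w$, $\rho\wt\theta(1-a^{-1})$ and $\rho\wt\theta(b-1)$, respectively, then add and integrate. The terms $(P-\wt P)\div w$ cancel, and we get
\begin{multline*}
\cH'=\int\bigl(-Q(\nabla w)+(1-b^{-1})Q-(b-1)\wt Q\bigr)\\
+\kappa\int\bigl((1-b^{-1})\Delta\theta-(b-1)\Delta\wt\theta\bigr)+\int R,
\end{multline*}
with
$$|R|\leq C\bigl((1+|w|)\wt h+|a-1||w|+\rho|b-1||w|+|a-1||b-1|\bigr).$$
The first integrand equals $-b^{-1}Q(\nabla u-b\nabla\wt u)\leq0$. Integrating by parts, the second integral equals
$$-\int\wt\theta|\nabla\log b|^2-\int g(b)^2\Delta\wt\theta.$$
We have $|b-1|\leq C|g(b)|$ if $b\leq2$, and $|b-1|\leq Cg(b)^2$ if $b\geq2$. Likewise, $(a-1)^2\leq C\wt h$ if $a\leq2$, and $|a-1|\leq C\wt h$ if $a\notin[\frac12,2]$. Going through these cases gives $|R|\leq C(1+|w|)\wt h+Cg(b)^2$. Therefore
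$$\cH'+c\int|\nabla\log b|^2\leq C(1+\|w\|_{L^\infty})\cH+C\int g(b)^2.$$

The last integral is not weighted by $\rho$. To handle it, set $r=\min(\sqrt t,1)$. By Theorem \ref{thm1} and Step 1,
$$r\|w\|_{L^\infty}+r^2\|b\|_{L^\infty}+\|\rho^{-1}\|_{1,r}\leq C.$$
Moreover, $|\nabla g(b)|^2\leq C(1+b)|\nabla\log b|^2$. Summing Lemma \ref{l:poinc} over balls of radius $r$ gives
$$\int g(b)^2\leq\delta\int|\nabla\log b|^2+C_\delta\cH.$$
Hence $\cH'\leq C(1+t^{-1/2})\cH$, and \eqref{stab} follows.

We conclude by a category argument, in the spirit of the one used by Lions for the planar Euler equations \cite{Lions}. Let $\cG$ be the set of points of $\cX$ at which the oscillation of the map $U_0\mapsto\Xi(U)$, defined on regular data, vanishes. It is a $G_\delta$ set. By \eqref{stab} it contains the regular data, so it is dense. As $C(\R_+;L^2)$ is completely metrizable, the map extends continuously to $\cG$. By Step 2, its values correspond to solutions as in (i). This proves (iii).\qed

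\section{The proof of optimality}\label{s:opt}

For part (i) of Theorem \ref{thm3}, apply \eqref{equiv} with $t=r^2\leq T$ and $\beta=\delta$. Since $\|\rho(t)\|_{1,\sqrt t}\leq C$, we get
$$r^2\|E_0\|_{1,r}\leq C\bigl(t\|E(t)\|_{1,\sqrt t}+\delta\bigr)\leq C\delta.$$

We turn to part (ii). The mechanism is that the kinetic energy is quickly turned into heat, after which the temperature at the origin is of order $\delta^2/t$.

Take $M=1$ and, without loss of generality, $T\leq T_0$. For small $\delta$, Theorem \ref{thm2} gives a global regular solution with $\cE\leq C\delta^2$. By uniqueness, it is radial. Hence $\omega=0$, $u(t,0)=0$ and $|u|\leq|x||\nabla u|$.

Assume that $|\log\rho|\leq A$ on $[0,T]\times\R^2$. From now on, constants may depend on $A$, $T$ and $w$, but not on $\delta$ or $\ell$. Set $L=\log(1/\ell)$ and $Z=1+\delta^{2+2\alpha}L$.

For $t\leq T$, we have $[E_0]_t\leq C(\delta^2\min(1,t/\ell^2)+t)$. Applying Theorem \ref{thm1} on each interval $[0,t]$ gives
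$$\int_0^T\bigl(\|u\|_{L^\infty}^2+\|\theta\|_{L^\infty}\bigr)dt\leq C\int_0^T\bigl(\delta^2\min(1,t/\ell^2)+t\bigr)^\alpha\frac{dt}t\leq C(1+\delta^{2\alpha}L).$$
Under our assumption on $\rho$,
$$(P-1)^2+(E-c_v)^2\leq C(1+|u|^2+\theta)\,h(U).$$
Testing the momentum equation with $u$ bounds $\nabla u$ in $L^2_{t,x}$ in terms of $\|u_0\|_{L^2}$ and $\|P-1\|_{L^2_{t,x}}$. Altogether,
\begin{equation}\label{L2}
\int_0^T\bigl(\|P-1\|_{L^2}^2+\|E-c_v\|_{L^2}^2+\|\nabla u\|_{L^2}^2\bigr)dt\leq CZ.
\end{equation}

Let $\Gamma=-\frac1{2\pi}\chi\log|x|$, where $\chi\geq0$ is smooth, supported in $B(0,1)$ and equal to $1$ near $0$. Then $\Gamma\geq0$ and $-\Delta\Gamma=\delta_0+k$, where $\delta_0$ is the Dirac mass at the origin and $k\in C_c^\infty$. Testing the energy equation with $\Gamma$ gives
$$\kappa\theta(t,0)=-\frac d{dt}\int E\Gamma+\int\bigl((E+P)u-Su\bigr)\cdot\nabla\Gamma-\kappa\int k\theta.$$
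The middle integrand is supported in $B(0,1)$ and bounded by $C(E+|\nabla u|)|\nabla u|$. For small $\ell$ we have $\int E_0\Gamma\geq c\delta^2L$, while $\int E(T)\Gamma\leq C$ by \eqref{est1}. So \eqref{L2} yields
\begin{equation}\label{hot}
\int_0^T\theta(t,0)\,dt\geq c\delta^2L-CZ.
\end{equation}

Since $\omega=0$, the momentum equation reads $\d_t(\rho u)+\div(\rho u\otimes u)=\nabla F$. We may test it with $\nabla\Gamma$, because $u=O(|x|)$. This gives
$$F(t,0)=\frac d{dt}\int\rho u\cdot\nabla\Gamma-\int\rho u\otimes u:\nabla^2\Gamma-\int kF.$$
The second integrand is bounded by $C|\nabla u|^2$. The first integral is $O(1)$ at $t=0$ and at $t=T$. Hence $|\int_0^TF(t,0)\,dt|\leq CZ$ by \eqref{L2}.

Finally, the origin is a trajectory, so $\nu\frac d{dt}\log\rho(t,0)=-(F+P)(t,0)$. It follows that
$$\int_0^T\theta(t,0)\,dt\leq e^A\int_0^TP(t,0)\,dt\leq CZ.$$
Comparing with \eqref{hot}, we obtain $\delta^2L\leq C(1+\delta^{2+2\alpha}L)$. This fails if $\delta$ is small enough and $L$ is then taken large enough. The proof of Theorem \ref{thm3} is complete.\qed

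\end{document}
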